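# Bounded plurisubharmonic functions and universal coverings of smooth projective varieties

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. The null directions. 3. An analytic equivalence relation. 4. Amenable normal subgroups. 5. Compactness of the classes. 6. Some applications.

## 1. Introduction

Let $X$ be a smooth connected complex projective variety of dimension $n$. Shafarevich asked whether its universal covering is holomorphically convex. Katzarkov [Ka] proved this for virtually nilpotent $\pi_1(X)$. He also asked what function theory survives when the group has no infinite linear representation.

The linear case has since been settled [E], [EKPR], [BBT]. Beyond it the conjecture is false [O1], [O2], and there are infinite projective groups with no nontrivial finite quotient [HW]. In this paper we show that a plurisubharmonic (psh) form of the conjecture holds almost everywhere, with no linearity assumption.

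Let $\widetilde X\to X$ be a connected Galois covering with group $\Gamma$. Campana [Ca] and Kollár [Ko] constructed an almost holomorphic fibration
$$\mathbf{Sh}:X\dashrightarrow \mathbf{Sh}_\Gamma(X).$$
Its general fibers lift to compact subvarieties of $\widetilde X$, and every compact irreducible subvariety through a very general point of $\widetilde X$ lies over a fiber. Holomorphic convexity would imply that the functions on $\widetilde X$ detect all directions transverse to these fibers.

**Definition 1.1.** The covering is *generically large* if $\dim\mathbf{Sh}_\Gamma(X)=n$. The *Levi form* of a psh function $w$ is the absolutely continuous part of $i\partial\bar\partial w$.

Our main result is the following.

**Theorem 1.1.** *Suppose that $\Gamma$ has no infinite amenable normal subgroup. Then $\widetilde X$ carries a bounded psh function whose Levi form has kernel exactly $\ker d\,\mathbf{Sh}$ at almost every point.*

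For universal coverings this gives:

**Theorem 1.2.** *If the universal covering of $X$ is generically large, then either it carries a bounded psh function whose Levi form is positive definite almost everywhere, or $\pi_1(X)$ has an infinite amenable normal subgroup.*

Abelian varieties show that the hypothesis on $\Gamma$ cannot be dropped. It holds for the quotient of any group by its amenable radical, so Theorem 1.1 says something about every nonamenable fundamental group. The group may be simple, or have property (T).

**Corollary 1.1.** *If the covering in Theorem 1.1 is generically large, then the union of all nonconstant entire curves in $X$ has measure zero.*

**Corollary 1.2.** *In the situation of Theorem 1.1, suppose that a nonempty open subset of $\widetilde X$ has a proper pluriharmonic map to an open subset of $\mathbb R^r$. Then $\dim \mathbf{Sh}_\Gamma(X)\le r$.*

Conclusions of the second kind were known from Hodge theory for coverings with many ends [NR] and for unbounded $p$-adic representations [Z]. Theorem 1.1 does not produce holomorphic functions or an exhaustion. Blowing up a point shows that its conclusion cannot hold at every point.

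The proof has four steps. Suppose that all bounded psh functions annihilate a measurable field of directions.

1. Determinants formed from $L^2$ sections of an ample bundle are then insensitive to an algebraic foliation containing that field (Section 2).
2. The leaves lie in the classes of a closed analytic relation on $\widetilde X$ (Section 3).
3. The elements of $\Gamma$ that move these classes only slightly generate an amenable normal subgroup (Section 4).
4. If that subgroup is finite, the classes are compact (Section 5).

Several ideas come from earlier work. Lyons and Sullivan [LS] related nonamenability to bounded harmonic functions. The use of determinants as energies follows Berman and Boucksom [BB]. Closing up the holonomy to a Lie group appears in Mok [Mo], and amenability forces solvability in Carrière–Ghys [CG]. The order "discreteness, then finite volume" is also used in [O3], for maps defined by Hilbert-valued holomorphic tensors. No such tensors are available here, and the relation has to be built from a measurable field.

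We use the standard theory of psh functions as in [D]: Hartogs compactness, Siu's theorem, Skoda's estimates, Nadel's coherence theorem and the Ohsawa–Takegoshi theorem. We fix a Kähler form $\omega$ on $X$, identify $\Gamma$-invariant objects on $\widetilde X$ with objects on $X$, and pass to subsequences freely.

## 2. The null directions

### 2.1. An algebraic foliation

Choose a sequence $w_j$ that is $L^1_{\rm loc}$-dense among the psh functions $\widetilde X\to[-1,0]$, and put
$$\mathcal N_x=\bigcap_j\ker\partial w_j(x).$$
Convergence of psh functions in $L^1_{\rm loc}$ implies convergence of their gradients. So every bounded psh function has $\partial w=0$ on $\mathcal N$ almost everywhere, and $\mathcal N$ descends to $X$.

The function $w=\sum2^{-j}e^{w_j}$ satisfies $i\partial\bar\partial w\ge\sum 2^{-j}e^{w_j}i\partial w_j\wedge\bar\partial w_j$. The kernel of its Levi form therefore lies in $\mathcal N$. It contains $\ker d\,\mathbf{Sh}$, because $w$ is constant on the lifted fibers. It remains to prove that $\mathcal N\subset\ker d\,\mathbf{Sh}$ almost everywhere.

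Suppose this is false. Then $\Gamma$ is infinite, and $\mathcal N$ has a measurable section $\theta$ with $d\,\mathbf{Sh}(\theta)\ne0$ over a set $A$ of positive measure. Let $\mathcal C\subset TX$ be an irreducible algebraic subvariety of least dimension that contains $\theta(x)$ for a set of $x$ of positive measure, and shrink $A$ to this set. Then $\theta(A')$ is Zariski dense in $\mathcal C$ whenever $A'\subset A$ has positive measure.

The general fibers of $\mathcal C$ span an algebraic distribution $\mathcal F$, whose brackets generate a foliation $\mathcal G$. **We shall prove that $\mathcal G\subset\ker d\,\mathbf{Sh}$**, which is a contradiction.

Choose a section $\sigma$ of an ample Hermitian line bundle $L$ such that the following hold on $X^0=\{\sigma\ne0\}$:

- $\mathcal F$ has a basis $V_1,\dots,V_m$;
- the brackets of length at most $i$ span a subbundle for each $i$, and $\mathcal G$ has a basis of brackets $Y_j$, of lengths $l_j$, adapted to this filtration;
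- fields $W_i$ complete the $Y_j$ to a frame.

Write $V_a=\sum a_iV_i$ and $W_\xi=\sum\xi_iW_i$. After shrinking $A$, we have $\theta(x)=V_{a(x)}(x)$ with $a$ bounded. Put $a=0$ outside $A$.

Replacing $L$ by a power, we may assume by Hörmander's estimate that the space $H$ of $L^2$ holomorphic sections of $L$ on $\widetilde X$ is nonzero. It is infinite dimensional since $\Gamma$ is infinite.

### 2.2. Determinant considerations

For a nonnegative Hermitian form $Q$ on $H$, put $E(Q)=\log\det(1+Q)$. Our forms are bounded by a multiple of $\sup|s|^2$ over a ball. By Taylor expansion, their $j$-th eigenvalue is at most $Ce^{-cj^{1/n}}$. Thus $E(e^tQ)$ is finite, convex in $t$, and $O(t^{n+1})$.

If $\Phi$ is a holomorphic map from a bounded open set $D$ to a compact part of $\widetilde X$ over $X^0$, let $Q[\Phi](s)$ be the mean of $|(s/\sigma)\circ\Phi|^2$. We use two rules.

- If $\Phi$ and $z\in\mathbb C$ vary holomorphically, then $E(|z|^2Q[\Phi])$ is psh, by the Cauchy–Binet formula.
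- If $\Phi(D)\subset\Phi'(K')$ with $K'\subset D'$ compact, then $Q[\Phi]\le C(K',D')\,Q[\Phi']$, by the mean value inequality.

Put $J=2n+1$ and define, on the unit polydisc,
$$\Phi_{x,\alpha,\beta}(\zeta^1,\dots,\zeta^J,\xi)=\exp(\alpha V_{\zeta^J})\circ\cdots\circ\exp(\alpha V_{\zeta^1})\circ\exp(\beta W_\xi)(x).$$
Let $\varpi=c|\sigma|^\mu$, with $c$ small and $\mu$ a large integer. For $|\alpha|,|\beta|\le\varpi(x)$ this map is defined, keeps $|\sigma|\ge|\sigma(x)|/2$, and moves $x$ by at most $C(|\alpha|+|\beta|)/\varpi(x)$. For $\ell,\ell'\ge0$ set
$$f(\ell,\ell',t)=\sup_{x\in X^0}E\big(e^t\varpi^2\,Q[\Phi_{x,\,e^{-\ell}\varpi,\,e^{-\ell'}\varpi}]\big),\qquad\varpi=\varpi(x).$$
This function is convex, decreasing in $\ell$ and $\ell'$, increasing in $t$, and $O(t^{n+1})$ uniformly.

For a unit section $s$, the number $\log(\varpi^2Q(s))$ is convex in $\ell$ and uniformly bounded above. By min–max, the eigenvalues for the parameter $1$ are at most a constant times the $1/\ell$-th powers of those for $\ell\ge1$. Treating the eigenvalues above and below $e^{-t}$ separately, and arguing in the same way for $\ell'$, we get
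$$f(1,\ell',t/2\ell)\le f(\ell,\ell',t)+1,\qquad f(\ell,\ell'/2,t/4)\le f(\ell,\ell',t)+1.\tag{2.1}$$
The first inequality holds for $t\ge t_0(\ell)$, and the second for $t\ge t_0$.

For each integer $k$ we choose $t_k\ge e^k$ so that, with $F_k=f(1,k,t_k)$, the following hold.

**(a)** $F_k/t_k\to\infty$.

**(b)** There is $C$ such that, for each $R\ge2$ and all large $k$, we have $f(1,k,Rt_k)\le R^CF_k$ and $f(1,k,t_k/R)\ge R^{-C}F_k$.

**(c)** For every unit $s\in H$, the psh function $w_s=\max(t_k^{-1}\log|s/\sigma|^2,-4)$ is within $e^{-k^2}$, in $L^1(K^{(k)})$, of a bounded psh function on $\widetilde X$. Here $K^{(k)}$ is a fixed exhaustion by compact sets of the part of $\widetilde X$ over $X^0$.

Condition (a) holds if $t_k$ is large, because the forms have infinite rank. So does (c): as $t\to\infty$, every limit of functions $t^{-1}\log|s|^2$ is a nonpositive psh function or $-\infty$.

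For (b), the increments of $j\mapsto\log f(1,k,2^j)$ on $[j_0,4j_0]$ are nonnegative, with sum at most $C_nj_0$ for large $j_0$. The Hardy–Littlewood maximal inequality gives $j\in[2j_0,3j_0]$ at which their averages on both sides are bounded in terms of $n$. Take $t_k=2^j$.

By (2.1), (b) and convexity,
$$|\partial_{\ell'}f|\le CF_k/k,\qquad|\partial_tf|\le CF_k/t_k\qquad(\ell\ge1,\ \ell'\ge3k/4,\ t\le4t_k).\tag{2.2}$$

The next proposition says that a tube of width $e^{-k}$ about a small fixed piece of leaf has almost the same energy as a ball of radius $e^{-k}$.

**Proposition 2.1.** *Along a subsequence, $\mathcal E(\tau)=\lim f(k,k,\tau t_k)/F_k$ is a positive convex function on $[1/2,2]$, and*
$$\lim_{\ell\to\infty}\limsup_k f(\ell,k,\tau t_k)/F_k=\mathcal E(\tau).$$

Fix $\tau$ and put $d(\ell)=f(\ell,k,\tau t_k)-f(\ell+1,k,\tau t_k)$. This is decreasing in $\ell$.

**Lemma 2.1.** *Let $\varepsilon>0$. There is no subsequence with integers $\ell_k\le k$ tending to infinity such that $d_k:=d(\ell_k)\ge\varepsilon F_k/k$ and $d(\ell_k+i)/d_k\to1$ for all $i\in\mathbb Z$.*

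**Proof of Proposition 2.1.** By the lemma there is $i_0$ such that, for large $k$ and $i_0<\ell\le k$, either $d(\ell)\le\varepsilon F_k/k$ or $d(\ell+i_0)\le(1-1/i_0)\,d(\ell-i_0)$. Hence
$$d(\ell)\le\varepsilon F_k/k+C_\varepsilon e^{-c_\varepsilon\ell}F_k.\tag{2.3}$$
Summing from $\ell$ to $k$ proves the limit formula.

Now take $\varepsilon=1$ and sum between two fixed values of $\ell$. This gives $\limsup_k f(\ell,k,\tau t_k)/F_k\le\mathcal E(\tau)+Ce^{-c\ell}$. The left side is at least $c\ell^{-C}$ by (2.1) and (b). So $\mathcal E(\tau)>0$. ∎

### 2.3. A reduction to the case of a nilpotent Lie group

**Proof of Lemma 2.1.** Suppose that such a subsequence exists. Put $r=e^{-\ell_k}$, $\rho=e^{-k}$, $t=\tau t_k$ and
$$\widehat E(Q)=\big(E(e^tQ)-f(\ell_k,k,t)\big)/d_k.$$
For the forms below, $E(e^{4t_k}Q)=O(F_k)$. By convexity, multiplying $Q$ by $e^{o(t_k/k)}$ changes $\widehat E(Q)$ by $o(1)$. In particular constant factors do not matter.

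*Step 1: a homogeneous limit.* Regard $(\alpha,\beta,z)\sigma(x)^{-\mu}$ as a point of the bundle $(L^{-\mu})^{\oplus3}$. By the hypothesis and (2.2), the psh functions
$$e_k(x,\alpha,\beta,z)=\widehat E(|z|^2Q[\Phi_{x,r\alpha,\rho\beta}])$$
are uniformly bounded above on bounded parts of this bundle, and
$$\limsup e_k\le\log(|\alpha|/\varpi)+C\log^+(|\beta|/\varpi).\tag{2.4}$$
So they extend across $\{\sigma=0\}$. Their supremum on the compact torus bundle $|\alpha|=|\beta|=|z|=\varpi$ is $0$. A subsequence therefore converges in $L^1_{\rm loc}$ to a psh function $e\not\equiv-\infty$.

For almost every $x$ the convergence holds on the fiber. It is pointwise on $(\mathbb C^*)^3$, by convexity in the logarithms. By (2.4) and Liouville's theorem, $e-\log|\alpha|$ does not depend on $\alpha$.

*Step 2: the model.* Consider the charts
$$\chi_k(z,\xi)=\exp\Big(\sum r^{l_j}z_jY_j\Big)\circ\exp(\rho W_\xi)(x).$$
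By the nilpotent approximation theorem [Bel], the fields $\chi_k^*(rV_a)$ converge locally uniformly to the left invariant fields of degree one on a graded nilpotent Lie group $G_x$ generated in degree one. Its coordinates are the $z_j$. The theorem is proved by Taylor expansion, and applies to holomorphic fields with parameters. The limit does not depend on $\xi$, because $\rho\to0$.

Write $\delta_R$ for the dilations of $G_x$, acting trivially on $\xi$. In these charts, $\Phi_{x,r\alpha,\rho\beta}$ converges to
$$(\zeta,\xi)\mapsto(\exp(\alpha\zeta^1)\cdots\exp(\alpha\zeta^J),\ \beta\xi).$$
A product of $n$ such factors is generically submersive. A product of $2n$ factors is therefore submersive at points over the identity, arbitrarily close to $\zeta=0$.

Fix a free ultrafilter. For a compact set $K$ in the $(z,\xi)$-space, put
$$\mathbf e(K)=\inf_{\Omega\supset K}\ \lim_k\widehat E(Q[\chi_k|_\Omega]),$$
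where $\Omega$ runs over bounded open sets. Let $K_0$ be the product of a closed ball about the identity and a closed polydisc about $\xi=0$. Step 1 and the comparison rule give, for almost every $x$,
$$\mathbf e(\delta_RK_0)=\log R+O(1),\qquad0<R<\infty.\tag{2.5}$$
Put $K\cdot D_Ra=\{(z\exp(\zeta a),\xi):(z,\xi)\in K,\ |\zeta|\le R\}$.

*Step 3: for almost every $x\in A$, we have $\mathbf e(K\cdot D_Ra(x))=\mathbf e(K)$ for all $K$ and $R$.*

For fixed $(z,\xi)$, the holomorphic maps $x\mapsto\chi_k(z,\xi)$ tend to the identity. By Fubini, along a subsequence $a\circ\chi_k\to a(x)$ in $L^1_{\rm loc}$ for almost every $x$. Fix such an $x\in A$.

Let $K'=K\cdot D_Ra(x)$. Let $K_1$ be a compact neighbourhood of $K$, and $K_2$ a closed polydisc containing $K_1\cup K'$ in its interior. Given $0<\delta<1$, for large $k$ every bounded psh function $w$ on $\widetilde X$ satisfies
$$\sup_{K'}w\circ\chi_k\le(1-\delta)\sup_{K_1}w\circ\chi_k+\delta\sup_{K_2}w\circ\chi_k.\tag{2.6}$$
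Otherwise normalize counterexamples to have supremum $-1$ on $K_1$ and $0$ on $K_2$. They converge, together with their gradients, to a psh function inside $K_2$. Since $\partial w$ annihilates $V_{a(\cdot)}$, the limit is constant along the flow of $a(x)$. It is thus at most $-1$ on $K'$, contrary to Hartogs' lemma.

The Jacobian of $\chi_k$ is at least $e^{-Ck}$. By (c) and the mean value inequality, (2.6) holds for each $w_s$ with error $O(e^{-k})$, after a slight change of the compact sets. Let $\Omega_1\supset K_1$ and $\Omega_2\supset K_2$ be open. For a small neighbourhood $\Omega'$ of $K'$, the corresponding forms then satisfy, on unit vectors,
$$e^{-o(t_k/k)}Q'\le(Q_1+e^{-4t_k})^{1-\delta}(Q_2+e^{-4t_k})^\delta.$$
By Hölder's inequality,
$$1+e^{t-o(t_k/k)}Q'\le(1+e^{-t_k})(1+e^tQ_1)^{1-\delta}(1+e^tQ_2)^\delta.$$

Restrict to the span of the first $Ct^n$ eigenvectors of $Q'$. This changes the logarithmic determinant on the left by at most $1$, and decreases those on the right. Apply Hadamard's determinant inequality in a basis orthogonal for both forms on the right. We get
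$$\widehat E(Q')\le(1-\delta)\widehat E(Q_1)+\delta\widehat E(Q_2)+o(1).$$
Let $k\to\infty$, then $\delta\to0$, and shrink $\Omega_1$ to $K$.

*Step 4: the same holds for every $a\in\mathcal C_x$, provided $K\subset\{|\xi|<1\}$.*

In $\Phi_{x,r\alpha,\rho}$ replace the last flow by $\exp(r\zeta V_a)$, with $\zeta$ in the unit disc. Let $h_k(x,a,\alpha)$ be $\widehat E$ of the resulting form. It is psh. By (2.4) and (2.5), a subsequence converges, also on almost every fiber, to a psh function
$$h\le\log\max(|a|,|\alpha|)+C\log(1/\varpi)+C.$$
By Liouville's theorem, $h(x,Ra,R\alpha)=h(x,a,\alpha)+\log R$. Since $h$ is radial in $\alpha$, the function $h^\sharp(x,a,\zeta)=h(x,a,|\zeta|^{1/n})$ is psh as well.

Suppose $|a'-a(x)|\le\delta$ and $|\alpha|\le\delta^{1/n}$. The dilation weights are at most $n$, so the limiting image of our map lies in $(\delta_{C\delta^{1/n}}K_0)\cdot D_1a(x)$, for a suitable fixed $K_0$. By Step 3 and (2.5),
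$$h^\sharp(x,\cdot)\ \text{ has Lelong number at least }1/n\text{ at }(a,0)\tag{2.7}$$
for $a=a(x)$ and almost every $x\in A$.

Over almost every $x$, condition (2.7) is algebraic in $(x,a)$. Indeed $h^\sharp$ has logarithmic growth, so its multiplier ideals $\mathcal J_j$, defined by $e^{-2jh^\sharp}$, extend to $X\times\mathbb P^{m+1}$ and are algebraic. By Fubini and Ohsawa–Takegoshi, they restrict to the multiplier ideals on almost every fiber. By Skoda's estimates, (2.7) then says that each restricted $\mathcal J_j$ has order at least $j/n-m-1$ at $(a,0)$.

Zariski density now gives (2.7) for almost every $x\in A$ and **all** $a\in\mathcal C_x$.

For such $a$, homogeneity gives $h(x,Ra,\alpha)\le\log|\alpha|+C$ for large $R$. So $\mathbf e(K\cdot D_Ra)$ is bounded in $R$, for each compact $K\subset\{|\xi|<1\}$. For a small neighbourhood $\Omega$ of $K$, consider the map $\exp(rR\zeta V_a)\circ\chi_k$ on $\Omega\times\{|\zeta|<1\}$. The limit of its $\widehat E$ is convex and increasing in $\log R$, and bounded above. It is therefore constant. Comparing large and small $R$ proves Step 4.

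*Conclusion.* The set $\mathcal C_x$ spans $\mathbb C^m$. So a finite product of discs $\{\exp\zeta a\}$, with $a\in\mathcal C_x$, contains any given compact subset of $G_x$. Take $K_0\subset\{|\xi|<1\}$. Step 4 gives $\mathbf e(\delta_RK_0)\le\mathbf e(K_0)$ for all $R$, contrary to (2.5). ∎

## 3. An analytic equivalence relation

### 3.1. Angles between spaces of jets

Fix $\tau\in(1/2,2)$ at which $\mathcal E$ is differentiable. Put $t=\tau t_k$, $\rho=e^{-k}$ and $M=\lceil4t_k/k\rceil$.

Choose $x_k$ realizing $f(k,k,t)$ to within $1$, and assume that these points converge in $X$. Take an affine neighbourhood $X^1$ of the limit with étale coordinates and a generator $\sigma_1$ of $L$. For a multi-index $I$, define $\Lambda_I(x)\in H^*$ by
$$\Lambda_I(x)(s)=e^{t/2}(C_1\rho)^{|I|}\,\partial^I(s/\sigma_1)(x)/I!.$$
For $C_1$ large, the form at $x_k$ in the definition of $f(k,k,t)$ is at most $C\sum_I|\Lambda_I(x_k)|^2$. The terms with $|I|>M$ have total trace at most $1$.

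Multiply the remaining sum by $(M+1)^{-n}$, which changes $E$ by $o(F_k)$, and apply Cauchy–Binet. We obtain a set $S$ of indices of length at most $M$ such that $\Lambda_S=\bigwedge_{I\in S}\Lambda_I$ satisfies
$$\log\|\Lambda_S(x_k)\|^2\ge(\mathcal E(\tau)-o(1))F_k.\tag{3.1}$$
Let $v=|S|$. Since $\|\Lambda_I(x_k)\|\le Ce^{t/2}$, we have $F_k\le Cvt_k$. Hence $v\to\infty$ by (a).

There is a fixed section $\varsigma$ of a Hermitian line bundle, nonzero on $X^1$, such that $\varsigma^M\Lambda_I$ has no poles for $|I|\le M$. So
$$\varphi_k=(vM)^{-1}\log\|\Lambda_S\|^2+\log|\varsigma|^2-c_k,\qquad\max\varphi_k=0,$$
is $C\omega$-psh on $X$, with $C$ independent of $k$.

Let $P_x$ be the orthogonal projection of $H^*$ onto the span of the $\Lambda_I(x)$, $I\in S$. Then $P_{\gamma x}=\gamma P_x\gamma^{-1}$. Let $\lambda_1(x,y)\ge\dots\ge\lambda_v(x,y)$ be the singular values of $(1-P_y)P_x$. They are symmetric in $x$ and $y$, and
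$$\lambda_{i+j-1}(x,z)\le\lambda_i(x,y)+\lambda_j(y,z).\tag{3.2}$$

For rational $\eta\in(0,1)$, put $m=\lceil\eta v\rceil$ and
$$u_k^\eta(x,y)=\varphi_k(x)+\varphi_k(y)+(vM)^{-1}\log \mathsf e_m(\lambda_1^2,\dots,\lambda_v^2),$$
where $\mathsf e_m$ is the elementary symmetric function. A computation in a singular basis shows that
$$\sum_{T\subset S,\ |T|=m}\pm\,\Lambda_{S\setminus T}(x)\otimes\big(\Lambda_T(x)\wedge\Lambda_S(y)\big)\tag{3.3}$$
has squared norm $\|\Lambda_S(x)\|^2\|\Lambda_S(y)\|^2\mathsf e_m$. This vector is holomorphic. So $u_k^\eta$ is uniformly quasi-psh on $\widetilde X\times\widetilde X$, and $u_k^\eta\le o(1)$.

Pass to limits $\varphi$ and $u^\eta$, in $L^1_{\rm loc}$ and almost everywhere. We allow $u^\eta\equiv-\infty$. Let $\nu^\eta(x,y)\in[0,\infty]$ be the Lelong number of $u^\eta$. Almost everywhere,
$$b^\eta(x,y):=u^\eta(x,y)-\varphi(x)-\varphi(y)=\lim\frac2{vM}\sum_{i\le m}\log\lambda_i(x,y)\le0.$$
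Thus $\nu^\eta$ increases with $\eta$. By (3.2), for almost all triples,
$$b^{4\eta}(x,z)\le\max\big(b^\eta(x,y),\,b^\eta(y,z)\big).\tag{3.4}$$

Fix $x_0$ over $X^0\cap X^1$. Let $\mathcal L$ be the connected manifold of pairs near $(x_0,x_0)$ that lie on the same plaque of $\mathcal G$.

**Lemma 3.1.** *For each $\eta$ there is $\kappa_\eta>0$ such that $\nu^\eta\ge\kappa_\eta$ on $\mathcal L$ and on the diagonal $\Delta$.*

**Proof.** Fix small $\delta,\varepsilon>0$, and then $\ell$ large. Let $(x,y)$ be near $(x_0,x_0)$ and within $\rho$ of $\mathcal L$. By the submersivity in Step 2, the polydiscs of radius $2C_1\rho$ about $x$ and $y$ lie in the image of a fixed compact set under $\Phi_{x,e^{-\ell}\varpi,C_\ell\rho}$.

By Proposition 2.1, (2.2) and Cauchy–Binet, any wedge of $j$ of the functionals $\Lambda_I(x),\Lambda_I(y)$ then has
$$\log\|\cdot\|^2\le(\mathcal E(\tau\pm\delta)+\varepsilon)F_k\mp j\delta t_k$$
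for large $k$. Apply this to (3.3) with $j=v\pm m$, and use (3.1) to bound $c_k$ from below. We find
$$vMu_k^\eta(x,y)\le\big(\mathcal E(\tau+\delta)+\mathcal E(\tau-\delta)-2\mathcal E(\tau)+3\varepsilon\big)F_k-2\delta mt_k+CvM.$$

The second difference of $\mathcal E$ is $o(\delta)$, and $F_k\le Cvt_k$. For suitable $\delta$ and $\varepsilon$ we get $u_k^\eta\le-\kappa k$ within distance $e^{-k}$ of an open part of $\mathcal L$ containing $(x_0,x_0)$, with $\kappa>0$. The three circles inequality in the normal directions gives $u^\eta\le\kappa\log\operatorname{dist}(\cdot,\mathcal L)+C$ there. Siu's theorem extends the bound on $\nu^\eta$ to all of $\mathcal L$ and $\Delta$. ∎

### 3.2. The relation $Z$

Put $c_\eta=\kappa_{\eta/16}/8$ and
$$Z=\{(x,y):\nu^\eta(x,y)\ge c_\eta\text{ for all }\eta\},\qquad X^*=\{x\in\widetilde X:\nu(\varphi,x)=0\}.$$
The set $Z$ is closed, analytic, symmetric and invariant under the diagonal action of $\Gamma$. The complement of $X^*$ is a countable union of proper analytic subsets.

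**Lemma 3.2.** *Given $\eta$ and $c>0$, there is $\delta>0$ with the following property. Let $K\subset X$ be a compact set on which $\nu(\varphi)<\delta$. Suppose that*

- *$\nu^{\eta/16}\ge c$ at $(y_i,x_i)$ and at $(x_i',y_i')$;*
- *$y_i\to y$, $y_i'\to y'$ and $\operatorname{dist}(x_i,x_i')\to0$;*
- *$x_i$, $y$ and $y'$ lie over $K$.*

*Then $\nu^\eta(y,y')\ge c_\eta$.*

**Proof.** Uniformly for $x$ over $K$, the mean of $\varphi$ on $B(x,\varepsilon)$ is at least $\delta\log\varepsilon-C$. So for small $\varepsilon$, at least half of this ball consists of points where $\varphi\ge3\delta\log\varepsilon$. Call them good points of the ball.

Put $\kappa=\kappa_{\eta/16}$ and $\varepsilon'=\varepsilon^j$, with $j=\max(1,2\kappa/c)$. For large $i$, take good points $z,z_1,z_2,z_3,z'$ of the balls
$$B(y,\varepsilon),\quad B(y,\varepsilon'),\quad B(x_i,\varepsilon'),\quad B(y',\varepsilon'),\quad B(y',\varepsilon).$$
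Use the Lelong bound on $\Delta$ for the two outer consecutive pairs, and the hypothesis for the two inner ones. If $\delta$ is small in terms of $\kappa$ and $c$, then $b^{\eta/16}\le\frac\kappa2\log\varepsilon$ on all four pairs.

By (3.4) applied twice, $u^\eta\le b^\eta\le\frac\kappa2\log\varepsilon$ on a quarter of $B(y,\varepsilon)\times B(y',\varepsilon)$. Since $u^\eta\le0$, its mean there is at most $\frac\kappa8\log\varepsilon$. ∎

In particular, **$Z$ is an equivalence relation on $X^*$**, and there it is defined by the positivity of all the $\nu^\eta$. By density, $Z$ contains $\Delta$ and $\mathcal L$. Let $Z_1$ be an irreducible component containing $\mathcal L$. It contains $\Delta$. Write $\dim Z_1=n+p$ and $q=n-p$.

**Lemma 3.3.** *Every $o\in X^*$ outside a proper analytic subset has a neighbourhood $U=B\times B'$, a product of balls of dimensions $q$ and $p$, with projection $g:U\to B$, such that:*

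1. *$Z\cap(U\times U)=\{g(x)=g(y)\}$, and finitely many values of $\eta$ suffice to define this set.*
2. *For each $\varepsilon>0$ there is $\varepsilon'>0$ such that, for all $\gamma\in\Gamma$ and $x,x',y,y'\in U$,*
$$(\gamma x,y),\ (\gamma x',y')\in Z,\quad\operatorname{dist}(x,x')<\varepsilon'\quad\Longrightarrow\quad|g(y)-g(y')|<\varepsilon.$$

**Proof.** Let $(x,y)\in Z_1\cap(X^*\times X^*)$ be a smooth point of $Z$ where both projections are submersive. Take a $q$-dimensional submanifold $T$ through $x$, transverse to the fiber of $Z$ over $y$. Near $(x,y)$, the set $Z\cap(T\times\widetilde X)$ is the graph of a submersion $g$ from a neighbourhood of $y$ to $T$.

If $y',y''$ are near $y$ and $y',y'',g(y')\in X^*$, transitivity shows that $(y',y'')\in Z$ exactly when $g(y')=g(y'')$. Such pairs are dense in every irreducible analytic germ through $(y,y)$. So $Z=\{g(y')=g(y'')\}$ near $(y,y)$.

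Thus $Z$ is smooth at the general point of $\Delta$. The same argument applies at every smooth point $(o,o)$ with $o\in X^*$. Finitely many $\eta$ suffice by the Noetherian property.

For these $\eta$, take $\delta$ from Lemma 3.2 with $c=c_{\eta/16}$. Shrink $U$ so that (1) and $\nu(\varphi)<\delta$ hold near $\overline U$. A sequence of counterexamples to (2) would contradict Lemma 3.2. ∎

We call $U$ a *box*. We identify $B$ with any slice $B\times\{b_0\}$ that meets $X^*$. By transitivity, the maps in the next section do not depend on the slice.

## 4. Amenable normal subgroups

For $\gamma\in\Gamma$, take the $q$-dimensional components of
$$\{(a,a')\in B\times B:(\gamma a,a')\in Z\}.$$
By Lemma 3.3(2) and symmetry, their union is the graph of a biholomorphism $h_\gamma$ between open subsets of $B$, possibly empty. By transitivity on the dense set $X^*$, we have $h_\gamma h_{\gamma'}=h_{\gamma\gamma'}$ wherever the left side is defined.

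The graphs are closed and uniformly equicontinuous. This gives an extension property: *if $a$ and $h_\gamma(a)$ lie in a fixed compact subset of $B$, then $h_\gamma$ is defined on a ball of fixed radius about $a$.*

Say that $\gamma_i\to1$ if $h_{\gamma_i}\to\mathrm{id}$ uniformly on some nonempty open set. By the extension property and Vitali's theorem, the convergence then holds on all compact subsets of $B$. The notion is the same for overlapping boxes. The union of the boxes is connected, so the notion does not depend on the box. In particular it is invariant under conjugation.

We obtain a group topology on $\Gamma$, with basic neighbourhoods
$$\Gamma_\varepsilon=\{\gamma:|h_\gamma-\mathrm{id}|\le\varepsilon\text{ on }\overline{B_1}\},\qquad B_1=\tfrac12B.$$
Their intersection $N$ is a normal subgroup.

**Lemma 4.1.** *For each $j$ and $\delta>0$ there is $\varepsilon>0$ such that any $j$ elements of $\Gamma_\varepsilon$ have a common $\delta$-invariant unit vector in a multiple of the regular representation of $\Gamma$. In particular $N$ is amenable.*

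**Proof.** The Hilbert–Schmidt operators on $H^*$ embed in a multiple of the regular representation. Fix a small $\eta$. Suppose that $\varphi_k\to\varphi>-\infty$ at $x$ and $y$, and that $u^\eta(x,y)<\varphi(x)+\varphi(y)$. Since $\limsup u_k^\eta\le u^\eta$ everywhere, we get $\lambda_m(x,y)\to0$. Hence
$$\|P_x-P_y\|_{HS}^2\le(2\eta+o(1))\,v.\tag{4.1}$$

Given $\gamma_1,\dots,\gamma_j\in\Gamma_\varepsilon$ and $x=(a,b)\in\frac14B\times B'$, put $x_i=(h_{\gamma_i}(a),b)$. The maps $x\mapsto x_i$ have Jacobian close to $1$. So we can choose $x$ such that $x$ and all the $x_i$ lie in $X^*$ and $\varphi_k\to\varphi\ge-C_j$ at these points, with $C_j$ independent of $\varepsilon$.

Now $u^\eta(\gamma_ix,x_i)=-\infty$ and $u^\eta(x,x_i)\le\kappa_\eta\log\varepsilon+C$. For small $\varepsilon$, (4.1) applies to both pairs. Take the vector $P_x/\sqrt v$ with $k$ large. ∎

**Proposition 4.1.** *The completion $G$ of $\Gamma/N$ is a Lie group. The preimage $\Gamma_0$ in $\Gamma$ of its identity component $G^0$ is an amenable normal subgroup.*

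**Proof.** By Montel's theorem, $\Gamma_\varepsilon$ is precompact for small $\varepsilon$. So $G$ is locally compact, and its elements near $1$ are represented by holomorphic maps near the identity.

Suppose that all iterates of such a map $h$ stay close to the identity. A limit $\psi$ of the averages $(h+\dots+h^j)/j$ is then injective near $0$ and satisfies $\psi\circ h=\psi$. So $h=\mathrm{id}$. A locally compact group without small subgroups is a Lie group [MZ].

The group $\Gamma_0$ is normal, and is generated by each small $\Gamma_\varepsilon$. The kernel of its adjoint representation is central modulo $N$. If $\Gamma_0$ is not amenable, then neither is ${\rm Ad}(\Gamma_0)$. So each small $\Gamma_\varepsilon$ has a finite subset whose image generates a linear group that is not virtually solvable.

We use Breuillard's theorem [Br]: there is a number $N(d)$ such that, if a finite symmetric set $\Sigma\ni1$ in $GL_d(\mathbb C)$ generates a group that is not virtually solvable, then $\Sigma^{N(d)}$ contains two free generators.

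It follows that $\Gamma$ contains pairs of free generators arbitrarily close to $1$. By Lemma 4.1, the regular representation of the free group of rank two has almost invariant vectors. This is false. ∎

Now we use the hypothesis of Theorem 1.1. It makes $\Gamma_0$ finite. So $N$ is finite and $G$ is discrete. In particular $q\ge1$, since otherwise $N=\Gamma$. Moreover
$$\Sigma_0=\{\gamma:h_\gamma(B_1)\cap B_1\ne\emptyset\}\ \text{ is finite.}\tag{4.2}$$
Indeed, an infinite sequence in $\Sigma_0$ has a subsequence along which $h_{\gamma_i}$ and its inverse converge on fixed balls. Then $\gamma_i^{-1}\gamma_j\to1$.

## 5. Compactness of the classes

Statement (4.2) does not yet prevent a class from going to infinity along the poles of $\varphi$. We exclude this by a volume estimate.

### 5.1. Two results on Bergman kernels

The first is the extension of Berndtsson's theorem [Ber] to derivatives (see [BGY]). Let $\vartheta(z,y)$ be psh on a product of balls, and let $\xi$ be a fixed finite linear combination of derivatives in $z$. Then the logarithm of the norm of the functional $F\mapsto(\xi F)(z)$, on the Bergman space with weight $e^{-\vartheta(\cdot,y)}$, is psh in $(z,y)$.

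The second is a special case of [GZ1, Theorem 2.1]. Let $\vartheta$ be psh on a ball in $\mathbb C^n$, and smooth off a hypersurface not containing $y_0$. Let $\Psi<0$ be smooth off this hypersurface and $y_0$, with $\Psi=\log|y-y_0|^2+O(1)$ near $y_0$. Suppose that $\vartheta+n\Psi$ and $\vartheta+2n\Psi$ are psh. Then the Bergman kernel $\mathcal K_\vartheta$ satisfies
$$\mathcal K_\vartheta(y_0)e^{-\vartheta(y_0)}\ge c_n\Big/\limsup_{\varepsilon\to0}\ \varepsilon^{-2n}\operatorname{vol}\{y\text{ near }y_0:\Psi(y)<\log\varepsilon^2\}.\tag{5.1}$$

### 5.2. Functions with an exact pole

Fix a box $U$. Let $\eta$ be less than $1/32$ of each value used in Lemma 3.3(1). By Lemma 3.2, on pairs from $U\cap X^*$ we have $\nu^{2\eta}>0$ only on $Z$. In particular $u^{2\eta}\not\equiv-\infty$.

Choose the slice $B$ generically. By Fubini, almost every $y\in X^*$ is then *regular* in the following sense: for all $\gamma$ and almost every $a\in B$, the limits defining $\varphi$ and all the $u^{\eta'}$ hold at $y$, $a$ and $(\gamma a,y)$, and $\varphi$ and $u^{2\eta}$ are finite there.

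**Lemma 5.1.** *If $y,y'$ are regular and $(y,y')\in Z$, then $b^\eta(a,y)=b^\eta(a,y')$ for almost every $a\in B$.*

**Proof.** Let $\eta'<\eta$ and $m'=\lceil\eta'v\rceil$. Since $u^{\eta'}(y,y')=-\infty$, we have $M^{-1}\log\lambda_{m'}(y,y')\to-\infty$. Finiteness of $b^{2\eta}(a,y)$ gives $\lambda_m(a,y)\ge e^{-CM}$, with $C=C(a,y)$. By (3.2),
$$b^\eta(a,y')\le b^{\eta-\eta'}(a,y)\le b^\eta(a,y)+2C\eta'.$$
Let $\eta'\to0$, and exchange $y$ and $y'$. ∎

Cover a fundamental domain by finitely many coordinate balls $O'\Subset O$, and fix one of them. Let $O_\gamma\subset O$ be the largest open set carrying a holomorphic submersion $g_\gamma:O_\gamma\to B_1$ with $(\gamma g_\gamma(y),y)\in Z$. By transitivity $g_\gamma$ is unique. By (4.2), each point lies in at most $|\Sigma_0|$ of the sets $O_\gamma$.

Put $\widehat\varphi=\varphi+C|y|^2$ and
$$b_\gamma(a,y)=u^\eta(\gamma a,y)+C|a|^2-\varphi(y).$$
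For $C$ large and independent of $\gamma$, the functions $\widehat\varphi$ and $b_\gamma+\widehat\varphi$ are psh, and $b_\gamma$ is uniformly bounded above. By Lemma 5.1, for almost every $y\in O_\gamma$ the psh function $b_\gamma(\cdot,y)$ on $B$ **depends only on $a_0=g_\gamma(y)$**. Call it $\beta_{a_0}$.

Fix $m_1>2q/c_\eta$. For almost every $a_0$, the multiplier ideal $\mathcal J$ of the weight $e^{-m_1\beta_{a_0}}$ has an isolated zero at $a_0$. It vanishes there by the Lelong bound on $Z$. The zero is isolated by Fubini, because near a point of $Z\cap(U\cap X^*)^2$ the function $e^{-m_1u^\eta}$ is locally integrable off $Z$.

Let $\mathfrak m$ be the maximal ideal at $a_0$. Choose $D_0$ with $\mathfrak m^{D_0}\subset\mathcal J$, and put $r_D=\dim(\mathcal J+\mathfrak m^{D+1})/\mathfrak m^{D+1}$ for $D\le D_0$. These integers are constant for $a_0$ in a set $A_0\subset B_1$ of positive measure.

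Let $\mathcal H_y$ be the Bergman space of $B$ with weight $e^{-m_1b_\gamma(\cdot,y)}$, and let $j_a^D$ be the map taking $D$-jets at $a$. Define
$$\widetilde b_\gamma(a,y)=\log\sum_{D\le D_0}\big\|{\textstyle\bigwedge^{r_D+1}}\,j_a^D|_{\mathcal H_y}\big\|_{HS}^2.$$
Each term is a sum of squared norms of antisymmetrized derivative functionals on $B^{r_D+1}$. By the first result of 5.1, $\widetilde b_\gamma+m_2\widehat\varphi$ is psh, where $m_2=m_1(r_{D_0}+1)$. Also $\widetilde b_\gamma\le C$ on $B_1\times O$, and $\widetilde b_\gamma(\cdot,y)$ again depends only on $g_\gamma(y)$.

**Lemma 5.2.** *For almost every $y$ with $a_0=g_\gamma(y)\in A_0$, we have $\widetilde b_\gamma(a,y)=\log|a-a_0|^2+O(1)$ near $a_0$.*

**Proof.** The space $\mathcal H_y$ is a module over the polynomials and generates $\mathcal J$. So all the minors in question vanish at $a_0$. We must show that they generate $\mathfrak m$.

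Suppose that they vanish at $a_0+\epsilon w$, where $\epsilon^2=0$ and $w\in\mathbb C^q$. Let $R=(\mathcal O_{a_0}/\mathcal J)\otimes\mathbb C[\epsilon]$ and $z=a-a_0-\epsilon w$. The vanishing of the minors says that $R/(z)^{D+1}$ is free over $\mathbb C[\epsilon]$ for all $D\le D_0$. Moreover $(z)^{D_0+1}=0$ in $R$.

So multiplication by $z_i$ is strictly triangular in a basis of $R$, and has trace zero. Its trace is also $-\epsilon w_i\dim(\mathcal O_{a_0}/\mathcal J)$. Hence $w=0$. ∎

### 5.3. The volume estimate

Write $\operatorname{Jac}g_\gamma$ for the norm of $dg_\gamma^1\wedge\dots\wedge dg_\gamma^q$.

**Proposition 5.1.** *There are a measurable function $c>0$ on $A_0$ and a function $\mathcal B\in L^1(O')$, both independent of $\gamma$, such that*
$$c(g_\gamma)\,(\operatorname{Jac}g_\gamma)^2\le\mathcal B\qquad\text{almost everywhere on }O'\cap g_\gamma^{-1}(A_0).$$

**Proof.** Let $\varphi^{(j)}=(jm_2)^{-1}\log\mathcal K_{jm_2\widehat\varphi}$ be Demailly's approximation on $O$. Then $\varphi^{(j)}\ge\widehat\varphi-C$, and $e^{jm_2(\varphi^{(j)}-\widehat\varphi)}$ is locally integrable.

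Put $c_0=4nm_2$. By strong openness [GZ2], the weights $e^{-c_0\widehat\varphi}$ and $e^{-m_3\widehat\varphi}$ have the same multiplier ideal near $\overline{O'}$ for some $m_3=(1+\varepsilon)c_0$. We have
$$e^{-c_0\widehat\varphi}\le e^{-m_3\varphi^{(j)}}+e^{(m_3/\varepsilon)(\varphi^{(j)}-\widehat\varphi)}.$$
Fix $j\ge2q$ with $jm_2\ge m_3/\varepsilon$, and put $\vartheta=m_3\varphi^{(j)}$. The multiplier ideal of $e^{-\vartheta}$ is then contained in that of $e^{-m_3\widehat\varphi}$. Locally $\mathcal K_\vartheta$ is comparable to a finite sum of squares of elements of the first ideal. So
$$\mathcal B=\mathcal K_\vartheta\, e^{-m_3\widehat\varphi}\in L^1(O').$$

Take a generic $y_0$ such that $a_0=g_\gamma(y_0)$ is a density point of $A_0$. Put $d=j-q+1$. By Lemma 5.2, the weight $e^{-j\widetilde b_\gamma(\cdot,y_0)}$ has multiplier ideal $\mathfrak m^d$ at $a_0$. For $|I|=d$, take the function of least weighted norm on $B_1$ with leading term $(a-a_0)^I$. Its norm depends only on $a_0$. Extend it by Ohsawa–Takegoshi to a function $G_I(a,y)$ on $B_1\times O$, with weight $e^{-j(\widetilde b_\gamma+m_2\widehat\varphi)}$.

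Since $\widetilde b_\gamma\le C$, the definition of $\varphi^{(j)}$ gives
$$\Theta(y):=R(a_0)^{-1}e^{jm_2(\widehat\varphi(y_0)-\varphi^{(j)}(y))}\sum_I|G_I(a_0,y)|^2\le1\quad\text{on }O,$$
where $R(a_0)$ depends only on $a_0$.

By Fubini and Lemma 5.2, $G_I(\cdot,y)$ vanishes to order $d$ at $g_\gamma(y)$ for a set of $y$ of positive measure near $y_0$. It therefore does so for all $y$ near $y_0$. Hence
$$G_I(a_0,y)=(a_0-g_\gamma(y))^I+o(|a_0-g_\gamma(y)|^d).$$

Let $\pi$ be the orthogonal projection onto $\ker dg_\gamma(y_0)$, and put
$$\Psi=\tfrac1d\log\big(\Theta+|\pi(y-y_0)|^{2d}\big)-C<0.$$
The function $\Psi+2m_2\varphi^{(j)}$ is psh, because $j\le2d$. The other singularities of $\Psi$ and $\vartheta$ lie in a hypersurface avoiding $y_0$. So (5.1) applies, and gives
$$\mathcal K_\vartheta e^{-\vartheta}\ge c\,R(a_0)^{-q/d}\,e^{-2qm_2(\varphi^{(j)}-\widehat\varphi)}(\operatorname{Jac}g_\gamma)^2\qquad\text{at }y_0.$$
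Since $m_3\ge2qm_2$ and $\varphi^{(j)}\ge\widehat\varphi-C$, the proposition follows. ∎

**End of the proof of Theorem 1.1.** For almost every $a\in B_1$, the analytic set $Z_a=\{y:(a,y)\in Z_1\}$ has pure dimension $p$. At almost all of its points, $y\in X^*$, the set $Z$ is smooth at $(a,y)$, and both projections are submersive. Near $a$, the fiber of $Z$ over such a $y$ is the plaque $\{a\}\times B'$, which is transverse to $B$. So $\gamma Z_a\cap O'$ is contained in $g_\gamma^{-1}(a)$ up to a null set.

The coarea formula, Proposition 5.1 and the bounded overlap of the $O_\gamma$ give
$$\int_{A_0}c(a)\sum_\gamma\operatorname{vol}(\gamma Z_a\cap O')\,da\le|\Sigma_0|\int_{O'}\mathcal B<\infty.$$
This holds for each of the finitely many balls $O'$. Thus $Z_a$ has finite volume for almost every $a\in A_0$. It is then compact, by Lelong's lower bound for its volume in a small ball about each of its points.

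The plaques over these $a$ fill a subset of $U$ of positive measure. By the defining property of $\mathbf{Sh}$, almost all of them lie over its fibers. So $\ker dg\subset\ker d\,\mathbf{Sh}$ on $U$.

Finally $Z_1\supset\mathcal L$, so analytic continuation along $\Delta$ gives $\mathcal G\subset\ker dg$. Hence $\mathcal G\subset\ker d\,\mathbf{Sh}$. This is the contradiction announced in 2.1. ∎

Theorem 1.2 is the case $\Gamma=\pi_1(X)$ and $\ker d\,\mathbf{Sh}=0$.

## 6. Some applications

**Proof of Corollary 1.1.** We have shown that $\mathcal N=0$ almost everywhere. At almost every $x$, each $w_j$ is differentiable in the $L^1$ sense. The mean value inequality then gives
$$w_j(x+z)\le w_j(x)+dw_j(z)+o(|z|).$$
An entire curve through the image of $x$ lifts to a curve $x+\zeta^l\theta+\cdots$, with $\theta\neq0$. Each $w_j$ is constant on it by Liouville's theorem. So $dw_j(\zeta\theta)\ge0$ for all $\zeta\in\mathbb C$, and $\theta\in\mathcal N_x$. This can happen only on a null set. ∎

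**Proof of Corollary 1.2.** Let $h=(h_1,\dots,h_r)$ be the map, restricted to a connected component. Let $\partial h_1,\dots,\partial h_l$ be a maximal generically independent subset of the forms $\partial h_i$. We may assume $l<n$.

For a cutoff function $\chi\ge0$ on the target, the form
$$T=\chi(h)\bigwedge_{i\le l}i\,\partial h_i\wedge\bar\partial h_i$$
is closed, positive and compactly supported. For the function $w$ of Theorem 1.1, Stokes' theorem gives $\int i\partial\bar\partial w\wedge T\wedge\omega^{n-l-1}=0$. So the Levi form of $w$ vanishes on $\bigcap\ker\partial h_i$ almost everywhere on a nonempty open set. Its rank is therefore at most $l\le r$. ∎

The argument leaves two questions open. In both, $\widetilde X$ is generically large and $\Gamma$ is as in Theorem 1.1.

**Question 1.** Can $w$ be chosen continuous, and strictly psh over a Zariski open subset of $X$? This would turn Corollary 1.1 into the Green–Griffiths–Lang conjecture for these varieties.

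**Question 2.** Does $\widetilde X$ carry a nonzero $L^2$ holomorphic $n$-form?
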